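\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\def\co{\colon\thinspace}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\im}{\mathrm{im}\,}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bbe}{\boldsymbol\beta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The next-to-top term in knot Floer homology\\ via eight basepoints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a Seifert surface of genus $g>0$ for a knot $K$ in a closed oriented $3$--manifold $Z$. Working in a single Heegaard diagram, we give a short proof that
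\[\mathrm{rank}\,\HFK(Z,K,[F],g-1)\ge\mathrm{rank}\,\HFK(Z,K,[F],g),\]
and that the corresponding inequality holds in each Maslov grading. This recovers a theorem of Ni, without its hypotheses on $Z$ and on the $\mathbb Z/2\mathbb Z$--grading.
\end{abstract}

\section{Introduction}

The best understood part of the knot Floer homology of Ozsv\'ath--Szab\'o \cite{OSzKnot} and Rasmussen \cite{Ras} is its top Alexander grading. For a knot in $S^3$, this grading equals the genus \cite{OSzGenus}, and the rank there decides whether the knot is fibered \cite{Gh,NiFibred}.

Much less is known one step below. Baldwin and Vela-Vick proved that the next-to-top term of a nontrivial fibered knot is nonzero, and asked if the same is true of every nontrivial knot in $S^3$. Sivek asked whether its rank is always at least that of the top term \cite[Questions~1.11 and~1.12]{BVV}. Ni \cite[Theorem~1.1]{Ni} proved a Maslov graded form of this inequality, assuming that the ambient manifold $Z$ has $HF_{\mathrm{red}}(Z)=0$ and $b_1(Z)\le1$, and that the top term lies in one $\mathbb Z/2\mathbb Z$--grading. Other known cases include L-space knots \cite{HW}, knots with $w$--avoiding exterior \cite{BW}, and knots of torsion order one \cite{Zhu}.

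Our purpose is to give a simpler proof of Ni's theorem. The proof has no use for the three assumptions above, so we state the result without them.

\begin{thm}\label{thm:Main}
Let $K$ be a knot in a closed, connected, oriented $3$--manifold $Z$, bounding a Seifert surface $F$ of genus $g>0$. Take coefficients in any field $\mathbb F$. For every torsion $\mathfrak s\in\spinc(Z)$ and every $d\in\mathbb Q$,
\[
\dim\HFK_{d-1}(Z,K,\mathfrak s,[F],g-1)\ge\dim\HFK_d(Z,K,\mathfrak s,[F],g).
\]
For non-torsion $\mathfrak s$, the inequality holds with the Maslov gradings omitted.
\end{thm}

Taking $\mathbb F=\mathbb Q$ and summing over $\mathfrak s$ gives \cite[Theorem~1.1]{Ni}. Together with \cite{OSzGenus}, the theorem also answers the two questions above.

\begin{cor}
If $K\subset S^3$ has genus $g>0$, then
\[\mathrm{rank}\,\HFK(S^3,K,g-1)\ge\mathrm{rank}\,\HFK(S^3,K,g)>0.\]
\end{cor}

To prove Theorem~\ref{thm:Main}, we put four pairs of basepoints on $K$. This leaves the top term unchanged and adds three copies of it to the next-to-top term, so the task is to find four copies there. Each of the basepoints $z_1,\dots,z_4$ gives a map from the top term to the next-to-top term. Because $g>0$, we can arrange that $z_1,z_3$ face each other across one crossing of the Heegaard diagram, and $z_2,z_4$ across another. A relation between the two maps at either crossing then gives a cycle which splits into two independent cycles (Proposition~\ref{prop:Split}). These make up for the rank lost to the relations.

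\begin{rem}
The proof in \cite{Ni} goes through a vanishing theorem for the $U$--action on $HF^+$ of the zero surgery. It uses cobordism maps, the $H_1$--action, the computation of $HF^+$ of a surface times a circle, K\"unneth formulas and the surgery formula, and it handles $g\le2$ separately by taking connected sums. We need none of these, and we do not reprove the vanishing theorem. Our input is the symmetry of $\HFK$, the effect of extra basepoints, and the count of ends which proves $\partial^2=0$.
\end{rem}

\begin{rem}
Several ingredients come from earlier work. The pairs of arcs in Section~\ref{sect:Diagram} are modeled on those of Honda--Kazez--Mati\'c \cite{HKM}. Sliding them along $K$, and reading the Alexander grading from the number of coordinates in $F$, follows \cite{BVV}. The closest construction is that of Binns and Wan \cite[Section~3]{BW}, who build multi-pointed diagrams from a sutured diagram of the complement of $F$, with a different arrangement of curves and basepoints. The maps $\Psi_j,\Phi_i$ of Section~\ref{sect:Main} and their relations are the usual basepoint actions \cite{BL,SarMoving,Zemke}; with two basepoints they are the maps $\partial_z,\partial_w$ of \cite{Ni}. The use of the four quadrants at a crossing was suggested by Sarkar's description of saddle moves \cite{SarTau}.
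\end{rem}

Section~\ref{sect:Prelim} states the standard facts we need. Section~\ref{sect:Diagram} constructs the Heegaard diagram, and Section~\ref{sect:Main} contains the proof of Theorem~\ref{thm:Main}.

Throughout, Seifert surfaces are connected, and the indices $i,j$ lie in $\mathbb Z/4\mathbb Z$. We write $n_r(\phi)$ for the multiplicity of a Whitney disk $\phi$ at a point $r$, and say that $\phi$ {\it misses} $r$ if $n_r(\phi)=0$.


\section{Preliminaries on multi-pointed diagrams}\label{sect:Prelim}

Let $(\Sigma,\bal,\bbe,\mathbf w,\mathbf z)$ be a Heegaard diagram for $(Z,K)$ with four pairs of basepoints \cite{OSzLink,MOS}. We label them so that $K$ runs from $z_j$ to $w_j$ in the $\alpha$--handlebody, and from $w_j$ to $z_{j+1}$ in the $\beta$--handlebody. Let $\cA_j$ and $\cB_j$ be the components of $\Sigma\setminus\bal$ and $\Sigma\setminus\bbe$ with
\[
z_j,w_j\in\cA_j,\qquad z_j,w_{j-1}\in\cB_j.
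\]
We assume the diagram is {\it admissible}: no nonzero periodic domain is nonnegative and misses all the basepoints. Then only finitely many nonnegative classes in $\pi_2(\bx,\by)$ have prescribed multiplicities at the basepoints. A class with a holomorphic representative is nonnegative. Fix a coherent orientation system.

Let $C$ be the $\mathbb F$--vector space spanned by $\mathbb T_\alpha\cap\mathbb T_\beta$, with the differential $\partial$ which counts holomorphic disks of index one missing all the basepoints. Generators joined by a Whitney disk have the same Spin$^c$ structure $\mathfrak s_{\mathbf w}$. For $\phi\in\pi_2(\bx,\by)$, the Alexander grading $A$ with respect to $[F]$ and, in the torsion case, the Maslov grading $\mathrm{gr}$ satisfy
\[
A(\bx)-A(\by)=n_{\mathbf z}(\phi)-n_{\mathbf w}(\phi),\qquad \mathrm{gr}(\bx)-\mathrm{gr}(\by)=\mu(\phi)-2n_{\mathbf w}(\phi).
\]
More generally, let $\gamma_{\bx}$ be the union of the gradient flow lines through the coordinates of $\bx$. The relative Spin$^c$ structures of any two generators differ by the Poincar\'e dual of $\gamma_{\bx}-\gamma_{\by}$ \cite[Section~3]{OSzLink}. So, up to a universal sign, $A(\bx)-A(\by)$ is the intersection number of this cycle with $F$.

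We will use the symmetry \cite[Section~3]{OSzKnot}
\begin{equation}\label{eq:Sym}
\HFK(Z,K,[F],g)\cong\HFK(Z,K,[F],-g),
\end{equation}
and two general properties of multi-pointed diagrams. The first is the stabilization formula; see \cite[Proposition~2.3]{MOS}, and \cite[Theorems~2.4 and~2.5]{SarSign} for integer coefficients. Its proof is local and does not depend on $Z$.

\begin{thm}\label{thm:Stab}
There is an isomorphism
\[H_*(C,\partial)\cong\HFK(Z,K,[F])\otimes V^{\otimes3}\]
respecting Spin$^c$ structures and gradings, where $V$ is two-dimensional with generators in bigradings $(\mathrm{gr},A)=(0,0)$ and $(-1,-1)$.
\end{thm}

The second is the count of the ends of a one-dimensional moduli space, in which the exceptional terms come from boundary degenerations. See \cite[Theorem~5.5 and the proof of Lemma~4.3]{OSzLink}, and \cite[Section~5]{AE} for integer coefficients.

\begin{thm}\label{thm:Ends}
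Let $\phi\in\pi_2(\bx,\by)$ have $\mu(\phi)=2$. The sum
\[
\sum_{\substack{\phi_1*\phi_2=\phi\\ \mu(\phi_1)=\mu(\phi_2)=1}}\#\widehat{\mathcal M}(\phi_1)\cdot\#\widehat{\mathcal M}(\phi_2)
\]
is zero unless $\bx=\by$ and the domain of $\phi$ is one of the components $\cA_j$, $\cB_j$. In that case it is $\pm1$, with a sign depending only on the component.
\end{thm}

The values of these signs will play no role.


\section{A Heegaard diagram containing $F$}\label{sect:Diagram}

Divide a rectangle, from left to right, into four disks $D_1,\dots,D_4$ separated by three bands. Along its top edge attach a band from $D_1$ to $D_3$, a band from $D_2$ to $D_4$, and $g-1$ interlaced pairs of bands with all their ends on $D_4$. The result is an oriented surface of genus $g$ with connected boundary, made of four disks and $2g+3$ bands. Identify it with $F$, so that $K=\partial F$ runs along the bottom edge from left to right. See Figure~\ref{fig:F}.

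In each band draw two arcs, an $a$--arc and a $b$--arc, which run across the band and meet once, at its {\it center}. Draw them so that on each side of the band, $K$ meets first the $b$--arc and then the $a$--arc. Each of the two families of arcs cuts $F$ into four disks, one around each $D_j$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[fill=gray!12] (0,0) rectangle (11,1);
\foreach \xx/\kk/\mm in {4/1/3,7/2/4}{
\begin{scope}[shift={(\xx,1)}]
\fill[gray!12] (3.4,-0.04) -- (3.4,0) arc (0:180:3.4) -- (-3.4,-0.04) -- (-2.6,-0.04) -- (-2.6,0) arc (180:0:2.6) -- (2.6,-0.04) -- cycle;
\draw (3.4,0) arc (0:180:3.4);
\draw (2.6,0) arc (0:180:2.6);
\draw[blue,thick,densely dashed] (98:2.6)--(82:3.4);
\draw[red,thick] (82:2.6)--(98:3.4);
\fill (0,2.72) circle (1.2pt);
\node at (0,2.35) {$p_{\kk}$};
\fill (0,3.22) circle (1.2pt);
\node at (0,3.62) {$p_{\mm}$};
\end{scope}}
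\node at (3.55,3.92) {$c_1$};
\node at (7.45,3.92) {$c_2$};
\foreach \xx/\kk in {1/1,4/2,7/3,10/4}{
\node at (\xx,0.55) {$D_{\kk}$};
\fill (\xx,0) circle (1.5pt);
\node at (\xx,-0.3) {$z_{\kk}$};}
\foreach \xx/\kk in {2.5/1,5.5/2,8.5/3}{
\draw[blue,thick,densely dashed] (\xx-0.5,0)--(\xx+0.5,1);
\draw[red,thick] (\xx+0.5,0)--(\xx-0.5,1);
\fill (\xx,0) circle (1.5pt);
\node at (\xx,-0.3) {$w_{\kk}$};}
\end{tikzpicture}
\caption{The surface $F$ when $g=1$, before the $b$--arcs are slid to make room for $w_4$. The $a$--arcs are solid and the $b$--arcs are dashed.}\label{fig:F}
\end{figure}

Put $z_j$ on the bottom edge of $D_j$. For $j=1,2,3$, put $w_j$ on the bottom edge of the band between $D_j$ and $D_{j+1}$, between the ends of its two arcs. On the remaining segment of $K$, from $z_4$ to $z_1$, slide the ends of the $b$--arcs backwards, within a thin collar of the segment, until they all precede the ends of the $a$--arcs. Put $w_4$ between the two groups of ends. Now, for every $j$, the segment of $K$ from $z_j$ to $w_j$ meets no $a$--arc, and the segment from $w_j$ to $z_{j+1}$ meets no $b$--arc.

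Next we close up the arcs. The complement of $F\times[-1,1]$ in $Z$ is a balanced sutured manifold with suture $K$, so it has an admissible balanced diagram $(\Sigma_0,\bal_0,\bbe_0)$ with $\partial\Sigma_0=K$ \cite[Propositions~2.14 and~3.15]{Ju}. The closed surface $\Sigma=F\cup\Sigma_0$ separates $Z$. We are free to choose which side is called the $\alpha$--side, and will do so in Lemma~\ref{lem:Count}. Cutting the $\alpha$--side along the disks bounded by $\bal_0$ leaves a product $F\times I$. Hence each $a$--arc $a$ gives a disk $a\times I$ in the $\alpha$--side, which meets $F$ in $a$ and may be taken disjoint from the disks of $\bal_0$. Add the boundaries of these disks to $\bal_0$ to obtain $\bal$. Define $\bbe$ in the same way from $\bbe_0$ and the $b$--arcs. Each side is now cut into four balls, and $(\Sigma,\bal,\bbe,\mathbf w,\mathbf z)$ is a diagram for $(Z,K)$, labeled as in Section~\ref{sect:Prelim}.

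For $k=1,2$, let $c_k$ be the center of the band from $D_k$ to $D_{k+2}$. Two opposite quadrants at $c_k$ belong to the regions containing $z_k$ and $z_{k+2}$. Mark points $p_k,p_{k+2}$ in the other two, with $p_j$ on the side of the band along which $K$ runs from $D_j$ to $D_{j+2}$. Only a $b$--arc separates $p_j$ from $z_j$, and only an $a$--arc separates it from $z_{j+2}$. Thus
\begin{equation}\label{eq:p}
p_j\in\cA_j\cap\cB_{j+2}.
\end{equation}

For a generator $\bx$, let $|\bx|$ be the number of its coordinates in $F$. Let $[c_k\in\bx]$ be $1$ if $c_k$ is a coordinate of $\bx$, and $0$ otherwise.

\begin{lem}\label{lem:Count}
The diagram is admissible. For one of the two choices of the $\alpha$--side, every $\phi\in\pi_2(\bx,\by)$ satisfies
\begin{align}
n_{\mathbf z}(\phi)-n_{\mathbf w}(\phi)&=|\by|-|\bx|,\label{eq:Total}\\
(n_{z_k}+n_{z_{k+2}}-n_{p_k}-n_{p_{k+2}})(\phi)&=[c_k\in\by]-[c_k\in\bx],\quad k=1,2.\label{eq:Corner}
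\end{align}
\end{lem}
\begin{proof}
Let $P$ be a nonnegative periodic domain missing the basepoints. At the center of any band, $P$ vanishes in the two opposite quadrants facing the disks $D_j$. Its other two multiplicities there have sum zero, so they vanish too. Hence no curve meeting $F$ occurs in $\partial P$. So $P$ is zero on $F$ and is a periodic domain of $(\Sigma_0,\bal_0,\bbe_0)$, which forces $P=0$.

Let $S$ be either $F$ or a small disk around $c_k$, oriented as $F$ is. Travel around $\partial S$, adding up the jumps in the multiplicity of $\phi$ at the crossings with $\bal$. The total is the left side of (\ref{eq:Total}) or (\ref{eq:Corner}), respectively. It is also the signed number of times that the $\alpha$--part of the boundary of $\phi$ crosses $\partial S$. This $1$--chain joins $\bx$ to $\by$, so the total is
\[\pm\big(\#(\by\cap S)-\#(\bx\cap S)\big).\]
The sign depends only on whether $F$ is oriented as a subsurface of $\Sigma$ or oppositely. Since $\Sigma$ is oriented as the boundary of the $\alpha$--side, one of the two choices gives the plus sign.
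\end{proof}

We make this choice from now on.

\begin{lem}\label{lem:Alex}
If $\HFK(Z,K,[F],g)\ne0$, then $A(\bx)=g-|\bx|$ for every generator $\bx$.
\end{lem}
\begin{proof}
The flow lines $\gamma_{\bx}$ cross $F$ exactly $|\bx|$ times, all in the same direction. So $A(\bx)=\kappa-|\bx|$ for a constant $\kappa$, the sign being the one in (\ref{eq:Total}). Only $2g+3$ of the $\alpha$--curves meet $F$, so $0\le|\bx|\le2g+3$. By (\ref{eq:Sym}) and Theorem~\ref{thm:Stab}, there are generators with $A=g$ and with $A=-g-3$. The former give $\kappa\ge g$, and the latter give $\kappa\le g$.
\end{proof}


\section{Proof of the main theorem}\label{sect:Main}

Fix $\mathfrak s\in\spinc(Z)$. Let $T$ and $N$ be spanned by the generators in $\mathfrak s$ with $|\bx|=0$ and $|\bx|=1$, respectively. By (\ref{eq:Total}), both are subcomplexes of $C$, and we can define maps
\[
\Psi_j\co T\to N,\qquad \Phi_i\co N\to T,\qquad h_{ij}\co T\to T
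\]
by counting holomorphic disks of index one which have multiplicity one at $z_j$, at $w_i$, and at both $w_i$ and $z_j$, respectively, and miss all the other basepoints. Theorem~\ref{thm:Ends} gives
\begin{equation}\label{eq:Chain}
\partial^2=0,\qquad\partial\Psi_j+\Psi_j\partial=0,\qquad\partial\Phi_i+\Phi_i\partial=0,
\end{equation}
and, on $T$,
\begin{equation}\label{eq:PhiPsi}
\Phi_i\Psi_j+\partial h_{ij}+h_{ij}\partial=
\begin{cases}
\pm\mathrm{id}&\text{if $i=j$ (from $\cA_j$)},\\
\pm\mathrm{id}&\text{if $i=j-1$ (from $\cB_j$)},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
There is no term $\Psi_j\Phi_i$ here: by (\ref{eq:Total}), a disk which starts in $T$ and covers only the basepoint $w_i$ would end at a generator with $|\by|=-1$.

For $r\in\{p_1,\dots,p_4\}$, define $\partial^r,\Psi_j^r,\Phi_i^r,h_{ij}^r$ in the same way, but counting only the disks which also miss $r$. Apply Theorem~\ref{thm:Ends} to the classes missing $r$. It shows that these maps satisfy (\ref{eq:Chain}) and (\ref{eq:PhiPsi}) as well, except that a component $\cA_j$ or $\cB_j$ which contains $r$ now contributes $0$.

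A generator of $N$ has just one coordinate in $F$, so
\[N=N_0\oplus N_1\oplus N_2\]
as a vector space, where $N_1$ and $N_2$ are spanned by the generators containing $c_1$ and $c_2$, and $N_0$ by the rest. Let $\pi_k$ be the projection to $N_k$.

\begin{lem}\label{lem:Local}
Let $k\in\{1,2\}$, and let $\phi\in\pi_2(\bx,\by)$ be nonnegative.
\begin{itemize}
\item[(a)] If $c_k\notin\bx$ and $\phi$ misses $z_k,z_{k+2}$, then $c_k\notin\by$ and $\phi$ misses $p_k,p_{k+2}$.
\item[(b)] If $c_k\in\by$ and $\phi$ is counted by $\partial$ or by some $\Psi_j$, then $\phi$ misses $p_k,p_{k+2}$.
\end{itemize}
\end{lem}
\begin{proof}
By (\ref{eq:Corner}),
\[
n_{p_k}(\phi)+n_{p_{k+2}}(\phi)+[c_k\in\by]=n_{z_k}(\phi)+n_{z_{k+2}}(\phi)+[c_k\in\bx],
\]
and every term is nonnegative. In (a), the right side is $0$. In (b), it is at most $1$, because a disk counted by $\partial$ misses $\mathbf z$, while a disk counted by $\Psi_j$ has $n_{\mathbf z}=1$ and starts in $T$.
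\end{proof}

By Lemma~\ref{lem:Local}(a), $N_0$ is a subcomplex of $N$. For $k=1,2$, the same statement at the other crossing shows that the images
\begin{equation}\label{eq:Images}
\partial(N_k),\ \Psi_k(T),\ \Psi_{k+2}(T)\quad\text{lie in}\quad N_0\oplus N_k,
\end{equation}
and likewise for the maps with a superscript $r$. In particular, $N/N_0$ is the direct sum of the complexes $(N_1,\pi_1\partial)$ and $(N_2,\pi_2\partial)$.

Fix $d\in\mathbb Q$. (If $\mathfrak s$ is not torsion, ignore the Maslov gradings in what follows.) The maps $\Psi_j$ lower the Maslov grading by one, and the maps $\Phi_i$ raise it by one. Let $W$ be the image of $H_{d-1}(N_0)$ in $H_{d-1}(N)$, so that
\begin{equation}\label{eq:Exact}
0\longrightarrow W\longrightarrow H_{d-1}(N)\longrightarrow H_{d-1}(N_1)\oplus H_{d-1}(N_2)
\end{equation}
is exact. For $k=1,2$, define
\[
f_k\co H_d(T)\oplus H_d(T)\to H_{d-1}(N_k),\qquad f_k([x],[x'])=[\pi_k(\Psi_kx+\Psi_{k+2}x')].
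\]

\begin{prop}\label{prop:Split}
For $k=1,2$, we have $\dim W\ge2\dim\ker f_k$.
\end{prop}
\begin{proof}
We take $k=1$. For $k=2$, exchange $N_1$ with $N_2$ and shift the indices $i,j$ by one.

Let $([x],[x'])\in\ker f_1$. Choose $y\in N_1$ of grading $d$ with
\[\pi_1(\Psi_1x+\Psi_3x'+\partial y)=0.\]
For $r\in\{p_1,p_3\}$, set
\[
\zeta^r=\Psi_1^rx+\Psi_3^rx'+\partial^ry.
\]
By Lemma~\ref{lem:Local}(b), the superscripts do not affect the $N_1$--component, so $\pi_1\zeta^r=0$. By (\ref{eq:Images}), $\pi_2\zeta^r=0$. Thus $\zeta^r\in N_0$.

By Lemma~\ref{lem:Local}(a), we have $\partial^r=\partial$ on $T$ and on $N_0$, and $\Phi_i^r=\Phi_i$ on $N_0$. So (\ref{eq:Chain}), for the disks missing $r$, gives
\begin{align*}
\partial\zeta^r&=\partial^r\zeta^r=-\Psi_1^r\partial x-\Psi_3^r\partial x'=0,\\
\Phi_i\zeta^r&=\Phi_i^r\zeta^r=\Phi_i^r\Psi_1^rx+\Phi_i^r\Psi_3^rx'-\partial\Phi_i^ry.
\end{align*}
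Hence $[\zeta^r]\in W$, and its image under
\[\Phi=(\Phi_1,\Phi_2,\Phi_3,\Phi_4)_*\co H_{d-1}(N)\to H_d(T)^{\oplus4}\]
can be read from the version of (\ref{eq:PhiPsi}) for the disks missing $r$. The components involved are $\cA_1,\cB_1,\cA_3,\cB_3$. By (\ref{eq:p}), those not containing $p_3$ are $\cA_1$ and $\cB_3$, and those not containing $p_1$ are $\cA_3$ and $\cB_1$. Therefore
\[
\Phi[\zeta^{p_3}]=(\pm[x],\pm[x'],0,0),\qquad\Phi[\zeta^{p_1}]=(0,0,\pm[x'],\pm[x]),
\]
with signs independent of $x,x'$. So $\Phi(W)$ contains a copy of $\ker f_1$ in the first two summands of $H_d(T)^{\oplus4}$, and another copy in the last two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $t=\dim H_d(T)$ and $e_k=\dim\ker f_k$. Proposition~\ref{prop:Split} gives $\dim W\ge e_1+e_2$. By (\ref{eq:Images}), the image of the last map in (\ref{eq:Exact}) contains $\im f_1\oplus\im f_2$. Hence
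\begin{equation}\label{eq:Four}
\dim H_{d-1}(N)\ge(e_1+e_2)+(2t-e_1)+(2t-e_2)=4t.
\end{equation}

We may assume $\HFK(Z,K,[F],g)\ne0$. By Lemma~\ref{lem:Alex}, $T$ and $N$ are the summands of $C$ in $\mathfrak s$ with Alexander gradings $g$ and $g-1$, and $C$ vanishes in higher Alexander gradings. Theorem~\ref{thm:Stab} then gives $t=\dim\HFK_d(Z,K,\mathfrak s,[F],g)$ and
\[
\dim H_{d-1}(N)=\dim\HFK_{d-1}(Z,K,\mathfrak s,[F],g-1)+3t.
\]
Comparing this with (\ref{eq:Four}) proves the theorem.
\end{proof}


\end{document}
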